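\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\hk}{\hat k}
\newcommand{\hr}{\hat r}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Span}{span}

\title{Finitely many gaps at every coupling\\
for typical Schr\"odinger operators with several frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every analytic quasi-periodic potential has only finitely
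many spectral gaps, for all values of the coupling constant, if the frequency
vector is very singular. Two frequencies suffice on $\Z$, and three on $\R$.
The same conclusion holds in class $C^1$ on $\Z$ for almost every vector of two
or more frequencies, and in class $C^s$ for every minimal vector of at least
$30s+35$ frequencies.
\end{abstract}

\section*{Introduction}

The possible gap labels of a quasi-periodic Schr\"odinger operator form a dense
set. It has long been expected that the gaps themselves tend to be dense, so
that the spectrum is a Cantor set \cite{Si}. For operators on $\Z$ with one
frequency this expectation is now well confirmed. It holds for the almost
Mathieu operator at all irrational frequencies and all nonzero couplings
\cite{AJ}, and for large classes of analytic potentials \cite{GS,GJY,HSY}.
Cantor spectrum was recently shown to be prevalent among analytic one-frequency
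potentials, see \cite{Typ} and also \cite{Prev}. With several frequencies it is
Baire generic among continuous potentials \cite{ABD}. On the line it is also
generic among analytic potentials in the KAM regime, that is, for Diophantine
frequencies at small coupling or high energy \cite{El}.

Chulaevsky and Sinai \cite{CS} conjectured the opposite behavior for
\emph{large} potentials with two frequencies. Goldstein, Schlag and Voda
\cite{GSV} proved that the spectrum is indeed an interval for Diophantine
frequencies, large coupling, and an explicit class of analytic potentials; see
\cite{Pi} for the genericity of this class. Their proof relies on the positivity
of the Lyapunov exponent and on initial conditions that are verified at large
coupling. This leaves open the following question. Does a typical potential
with several frequencies recover a dense set of gaps, or at least infinitely
many gaps, when the coupling is small or the energy is high?

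We show that in three settings the answer is negative: a typical potential has
finitely many gaps \emph{at every coupling}. The statements require some
definitions.

Let $\T=\R/\Z$, and let $\X$ be $\Z$ or $\R$. For a continuous function
$v:\T^d\to\R$, a frequency vector $\omega\in\R^d$ and a phase $\theta\in\T^d$,
consider on $L^2(\X)$ the operator
\[
H(v,\omega,\theta)=H_0+v(\theta+x\omega),\qquad
H_0u(x)=\begin{cases}u(x+1)+u(x-1),&\X=\Z,\\ -u''(x),&\X=\R.\end{cases}
\]
Put $w=(1,\omega)$ and $D=d+1$ if $\X=\Z$, and put $w=\omega$ and $D=d$ if
$\X=\R$. We call $\omega$ \emph{minimal} if the $D$ coordinates of $w$ are
rationally independent. The spectrum is then independent of $\theta$, and we
denote it by $\Sigma(v,\omega)$. A \emph{gap} is a bounded component of the
complement of the spectrum in $\R$.

\begin{definition}[Almost every potential \cite{HSYo}]
A property holds for \emph{almost every} $V$ in a Banach space $\cB$ if it holds
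on a prevalent set. This is a Borel set $\mathcal G\subset\cB$ for which there
is a compactly supported probability measure $\mu$ with
$\mu(\mathcal G-V_0)=1$ for all $V_0\in\cB$.
\end{definition}

Prevalent sets are dense and are stable under countable intersections.

\begin{definition}[Very singular frequencies]
Let $D\ge3$, and let $w'\in\R^3$ consist of the first three coordinates of $w$.
A minimal $\omega$ is \emph{very singular} if for every large real $K$ there is
$k\in\Z^3$ with
\[
0<|k|\le K,\qquad |k\cdot w'|\le K^{-K}.
\]
\end{definition}

Khintchine \cite{Kh} constructed rationally independent vectors $w'$ with any
prescribed rate in place of $K^{-K}$, for instance $e^{-K^2}$. Applying
invertible rational matrices to one of them shows that very singular frequencies
are dense in $\R^d$.

For $\rho>0$, let $\mathcal A_\rho$ be the space of real functions on $\T^d$
that extend holomorphically to $\{|\operatorname{Im}\theta|<\rho\}$ and
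continuously to its closure, with the supremum norm.

\begin{Main}\label{thA}
Let $\X=\Z$ and $d\ge2$, or $\X=\R$ and $d\ge3$. Let $\omega$ be very singular
and $\rho>0$. Then for almost every $V\in\mathcal A_\rho$, the spectrum
$\Sigma(\lambda V,\omega)$ has finitely many gaps for all $\lambda\in\R$.
\end{Main}

In finite smoothness the frequencies need not be exceptional.

\begin{Main}\label{thB}
Let $\X=\Z$ and $d\ge2$. Lebesgue almost every $\omega\in\R^d$ has the following
property: for almost every $V\in C^1(\T^d)$, the spectrum
$\Sigma(\lambda V,\omega)$ has finitely many gaps for all $\lambda\in\R$.
\end{Main}

\begin{Main}\label{thC}
Let $\X=\Z$ or $\R$, let $s\ge1$ be an integer, and let $d\ge30s+35$. Let
$\omega\in\R^d$ be any minimal vector. Then for almost every $V\in C^s(\T^d)$,
the spectrum $\Sigma(\lambda V,\omega)$ has finitely many gaps for all
$\lambda\in\R$.
\end{Main}

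Thus the prevalence of Cantor spectrum among analytic potentials can fail at all
couplings at once as soon as there are two frequencies. On the line the gaps are
counted on the whole energy axis, so the spectrum contains a half-line. This is
the Bethe--Sommerfeld property, which is usually associated with dimension at
least two. Our method says nothing about a given potential, such as a
trigonometric polynomial, and we have not optimized the constants in
Theorem~\ref{thC}.

The proof uses neither Lyapunov exponents nor localization. Near a resonance
$k$, the angle $k\cdot\theta$ is almost frozen, and a term $F(k\cdot\theta)$ in
the potential just translates the spectrum by an amount that depends on this
angle. If $F$ is random, the translates of a narrow gap have no common point.
Wide gaps cannot be removed in this way, but we show that they are inherited
from the previous resonance, and that their number stays bounded as one
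resonance replaces another. The use of alternating resonances to cover all
scales is due to Yoccoz \cite{Yo}. It was applied to mixing in \cite{Fa} and to
Hamiltonian diffusion in \cite{FS}. Our probabilistic estimate is of Wegner type
\cite{We}. Varying the sampling function scale by scale was used for
localization by Chan \cite{Cha} and Chulaevsky \cite{Chu}. The comparison of
nearby frequencies follows Avron, van Mouche and Simon \cite{AMS}.

\section{Notations and definitions}

\subsection{General notations. Density of states}

Throughout, $\omega$ is minimal and $|\cdot|$ is the Euclidean norm. We write
$\|v\|_{\rm Lip}$ for the sum of $\|v\|_\infty$ and the Lipschitz constant of
$v$. Constants $C,c>0$ may depend on $\omega$, on a bound for
$\|v\|_{\rm Lip}$ and on other fixed parameters. They never depend on the step
$n$, the phase or the energy. We set
\[
\kappa=2\ \text{ if }\X=\Z,\qquad \kappa=3\ \text{ if }\X=\R .
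\]

For any $r\in\R^d$, minimal or not, the potential $x\mapsto v(\theta+xr)$ is
almost periodic. Let $\Sigma(r,\theta)$ be the spectrum of $H(v,r,\theta)$, and
let $N(E;r,\theta)$ be its integrated density of states. We omit $v$ from the
notation. The following facts are standard \cite{JM,AS}.

\begin{itemize}
\item[(N1)] The function $N$ is continuous and nondecreasing in $E$, and the
spectrum is its set of points of increase. It vanishes below the spectrum. As
$E\to+\infty$, it tends to $1$ on $\Z$ and to $\infty$ on $\R$. On $\R$, $N(E)$
is the mean number of zeros per unit length of any nonzero real solution of
$Hu=Eu$.
\item[(N2)] Neither $\Sigma$ nor $N$ changes if $\theta$ is replaced by
$\theta+xr$ with $x\in\X$.
\item[(N3)] If two almost periodic potentials differ by at most $\delta$
uniformly on $\X$, then their spectra are at Hausdorff distance at most
$\delta$, and $N_1(E-\delta)\le N_2(E)\le N_1(E+\delta)$.
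\end{itemize}

A \emph{label} is a number $\nu\in(0,1)$ if $\X=\Z$, and $\nu\in(0,\infty)$ if
$\X=\R$. For a label $\nu$, put
\[
G(\nu;r,\theta)=\{E: N(E;r,\theta)=\nu\},\qquad
g(\nu;r,\theta)=\min G(\nu;r,\theta).
\]
By (N1), $G$ is either a point or the closure of a gap, and $g$ is nondecreasing
in $\nu$. By (N3), $g$ moves by at most $\delta$ when the potential is changed
by at most $\delta$.

\subsection{Chains of resonances}

Fix $M\ge1$. Let $(\hk_n)_{n\ge n_0}$ be vectors of $\Z^D$ such that any $M+1$
consecutive ones are linearly independent. Consider the lattices
\[
\Lambda_n=\Z^D\cap\Span_\R(\hk_n,\dots,\hk_{n+M-1}),\qquad
L_n=\Z^D\cap\Span_\R(\hk_n,\dots,\hk_{n+M}).
\]
Then $L_n$ contains $\Lambda_n$ and $\Lambda_{n+1}$, and
$L_n=\Lambda_n+\Z l_n$ for some $l_n$. Let $l_n^\perp$ be the component of $l_n$
orthogonal to $\Lambda_n$. Define
\[
Q_n=|l_n^\perp|=\frac{\covol L_n}{\covol\Lambda_n},\qquad
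e_n=\dist(w,L_n^\perp),
\]
where each covolume is taken in the span of the lattice. Since $\omega$ is
minimal, $e_n>0$. Expanding the projection of $w$ to the span of $L_n$ in the
basis dual to $\hk_n,\dots,\hk_{n+M}$, we get
\begin{equation}\label{eq:en}
e_n\le\frac1{\covol L_n}\sum_{i=0}^M|\hk_{n+i}\cdot w|
\prod_{\substack{0\le j\le M\\ j\ne i}}|\hk_{n+j}|,
\qquad\text{and }\ \covol L_n\ge1 .
\end{equation}

\begin{definition}
Such vectors $\hk_n$, together with numbers $\sigma_n>0$, form a \emph{chain}
for $\omega$ if
\[
\sigma_{n+1}\le\sigma_n/2,\qquad Q_n^{-1}=o(\sigma_n),\qquad
e_n=o(\sigma_{n+1}^\kappa).
\]
\end{definition}

We increase $n_0$ whenever it is convenient. Let $k_n=\hk_n$ if $\X=\R$. If
$\X=\Z$, let $k_n\in\Z^d$ consist of the last $d$ coordinates of $\hk_n$. Put
\[
U_n=\{u\in\R^d:\ k_n\cdot u=\dots=k_{n+M-1}\cdot u=0\}.
\]

\subsection{Resonant frequencies and staggered potentials}

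\begin{lemma}\label{lem:res}
Given a chain, there are $r_n,u_n\in\R^d$ such that, for large $n$:
\begin{itemize}
\item[(a)] $k_n\cdot(xr_n)\in\Z$ for all $x\in\X$;
\item[(b)] $r_n-r_{n+1}\in U_{n+1}$, $u_n\in U_{n+1}$ and $k_n\cdot u_n=1$;
\item[(c)] $|r_n-\omega|=o(\sigma_{n+1}^\kappa)$;
\item[(d)] modulo $\Z^d$, every point of $U_n$ lies within $C/Q_n=o(\sigma_n)$
of the orbit $\{xr_n:x\in\X\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $e_n\to0$, the space $L_n^\perp$ is nonzero. Avoiding countably many
proper subspaces of it, choose $\hr_n\in L_n^\perp$ with $|\hr_n-w|\le2e_n$ that
is orthogonal to no integer vector outside $L_n$. By Kronecker's theorem, the
closure of $\R\hr_n$ in $\T^D$ consists of the points whose scalar products with
all vectors of $L_n$ are integers.

Let $\hat u\in\Lambda_n^\perp$. Take $|t|\le1/2$ with $l_n\cdot\hat u-t\in\Z$.
Then $\hat u-t\,l_n^\perp/Q_n^2$ belongs to this closure. Hence
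\begin{equation}\label{eq:dense}
\text{every }\hat u\in\Lambda_n^\perp\text{ lies within }1/Q_n\text{ of }
\R\hr_n+\Z^D .
\end{equation}

If $\X=\R$, put $r_n=\hr_n$. Then (a), (c) and (d) hold. Both $r_n$ and
$r_{n+1}$ are orthogonal to $\Lambda_{n+1}$. The vector $u_n$ exists because
$k_n,\dots,k_{n+M}$ are independent.

If $\X=\Z$, divide $\hr_n$ by its first coordinate, which is $1+O(e_n)$, and
write the result as $(1,r_n)$. Then (c) holds. A vector $(k^0,k)$ in the span of
$L_n$ satisfies $k^0=-k\cdot r_n$. This gives (a), the inclusion
$r_n-r_{n+1}\in U_{n+1}$, and the independence of $k_n,\dots,k_{n+M}$, so (b)
follows. For (d), apply \eqref{eq:dense} to $\hat u=(0,u)$ with $u\in U_n$. We
get $x\in\R$ such that $(x,xr_n)$ is within $1/Q_n$ of $(0,u)$ modulo $\Z^D$.
It remains to replace $x$ by the nearest integer.
\end{proof}

We fix such vectors $r_n,u_n$, and we put $m_n=2n^2+1$.

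\begin{definition}
A potential $v$ is \emph{$(n,p)$-staggered} if the following holds for every
label $\nu$ and every $\theta\in\T^d$ with $k_n\cdot\theta=0\bmod1$. No open
interval of length $2\sigma_n$ contains the point
\[
g\Bigl(\nu;\,r_n,\,\theta+\frac j{m_n}u_n\Bigr)
\]
for more than $p$ indices $j\in\{0,\dots,m_n-1\}$.
\end{definition}

\section{Proofs of the main theorems}

In this section the theorems are reduced to three propositions, which are proved
in Sections \ref{sec:gaps} and \ref{sec:chains}.

\subsection{A general criterion}

Let $\cB$ be a Banach space of real functions on $\T^d$ that contains the
trigonometric polynomials and embeds continuously in the Lipschitz functions.
Given a chain, let $b_n$ be the largest norm in $\cB$ of the functions
$\cos(2\pi l\,k_n\cdot\theta)$ and $\sin(2\pi l\,k_n\cdot\theta)$ for
$l=0,\dots,n^2$.

\begin{theorem}\label{th:gen}
Suppose that $\omega$ has a chain such that
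\begin{equation}\label{eq:sum}
\sum_n n^2\,b_n\,\sigma_n^{\beta}<\infty\qquad\text{for some }\beta\in(0,1).
\end{equation}
Then for almost every $V\in\cB$, the spectrum $\Sigma(\lambda V,\omega)$ has
finitely many gaps for all $\lambda\in\R$.
\end{theorem}

The deterministic part of the proof is the following statement.

\begin{proposition}\label{prop:count}
Fix a chain, an integer $p\ge1$ and a Lipschitz function $v$. If $v$ is
$(n,p)$-staggered for all large $n$, then $\Sigma(v,\omega)$ has finitely many
gaps.
\end{proposition}

To produce staggered potentials, let $t=(t_{n,j})$, for $n\ge n_0$ and
$0\le j<m_n$, be independent random variables, uniform on $[-1,1]$. Let $F_n$ be
the real trigonometric polynomial on $\T$ of degree at most $n^2$ such that
$F_n(j/m_n)=t_{n,j}$ for all $j$. Put
\begin{equation}\label{eq:probe}
P_t(\theta)=\sum_{n\ge n_0}\sigma_n^\beta F_n(k_n\cdot\theta).
\end{equation}
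The Fourier coefficients of $F_n$ have modulus at most $1$. So under
\eqref{eq:sum} the series converges in $\cB$ uniformly in $t$, and the law $\mu$
of $P_t$ has compact support.

\begin{proposition}\label{prop:prob}
Assume \eqref{eq:sum}, and fix an integer $p$ with $(1-\beta)p\ge d+5$. For
$R>1$, let $\mathcal E_{n,R}$ be the set of $V\in\cB$ such that $\lambda V$
fails to be $(n,p)$-staggered for some $\lambda$ with $1/R\le|\lambda|\le R$.
Then $\mathcal E_{n,R}$ is open, and for every $V_0\in\cB$ and all large $n$,
\[
\mathbb P\bigl(V_0+P_t\in\mathcal E_{n,R}\bigr)\le C\,m_n^{p+1}\sigma_n .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:gen}]
Let $\mathcal G$ be the set of $V$ that, for each integer $R>1$, belong to only
finitely many of the sets $\mathcal E_{n,R}$. It is a Borel set. Since
$\sigma_n$ decays at least geometrically, Proposition \ref{prop:prob} and the
Borel--Cantelli lemma give $\mu(\mathcal G-V_0)=1$ for every $V_0$. If
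$V\in\mathcal G$ and $\lambda\ne0$, Proposition \ref{prop:count} applies to
$v=\lambda V$. For $\lambda=0$ there are no gaps.
\end{proof}

\subsection{The chains for Theorems \ref{thA}, \ref{thB} and \ref{thC}}

\begin{proposition}\label{prop:chains}
Chains with the following properties exist.
\begin{itemize}
\item[(a)] If $\omega$ is very singular: $\sigma_n=K_n^{-K_n/4}$, where
$K_n=|\hk_n|$ and $n^{-2}\log K_n\to\infty$.
\item[(b)] If $\X=\Z$ and $d\ge2$, for Lebesgue almost every $\omega$:
$\sigma_n=K_n^{-1.1}$ and $|\hk_n|\le CK_n$, where $K_n=2^{(1.2)^n}$.
\item[(c)] If $s\ge1$ is an integer and $d\ge30s+35$, for every minimal
$\omega$: $\sigma_n=K_n^{-s-1}$ and $|\hk_n|\le K_n$, where $K_n=2^{2^n}$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thA}, \ref{thB} and \ref{thC}]
It suffices to check \eqref{eq:sum}. For $\cB=\mathcal A_\rho$, use the chain
(a) and $\beta=1/2$. Then
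\[
b_n\sigma_n^\beta\le\exp\bigl(K_n(2\pi\rho n^2-\tfrac18\log K_n)\bigr)
\le e^{-K_n}
\]
for large $n$. For $\cB=C^1$, use the chain (b) and $\beta=0.95$, which gives
$b_n\sigma_n^\beta\le Cn^2K_n^{-0.045}$. For $\cB=C^s$, use the chain (c) and
$\beta=(s+\frac12)/(s+1)$, which gives
$b_n\sigma_n^\beta\le Cn^{2s}K_n^{-1/2}$.
\end{proof}

\section{Closing the gaps}\label{sec:gaps}

\subsection{High energies and nearby frequencies}

In the next two lemmas $v$ is Lipschitz, $|r|\le|\omega|+1$, and $\theta$ is
arbitrary.

\begin{lemma}\label{lem:high}
Let $\X=\R$, and let $\bar q$ be the mean value of $q(x)=v(\theta+xr)$. For
every $\nu>0$ and every $E\in G(\nu;r,\theta)$,
\[
|E-\pi^2\nu^2|\le\|v\|_\infty,\qquad |E-\pi^2\nu^2-\bar q|\le C/\nu .
\]
In particular, for $0<\sigma\le1$, all gaps longer than $\sigma$ lie in
$\{|E|\le C\sigma^{-2}\}$.
\end{lemma}

\begin{proof}
The first inequality follows from (N3), since $\pi N(E)=\sqrt{\max(E,0)}$ for
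the zero potential. It implies the second one when $\nu$ is bounded, so we may
assume that $E$ is large. Let $u$ be a nonzero real solution of $-u''+qu=Eu$.
Put $f=\sqrt{E-q}$, and define a continuous angle $\varphi$ by requiring that
$(fu,u')$ be a positive multiple of $(\sin\varphi,\cos\varphi)$. Almost
everywhere,
\[
\varphi'=f+\frac{f'}f\sin\varphi\cos\varphi
=\sqrt E-\frac q{2\sqrt E}+O(E^{-1})>0 .
\]
The zeros of $u$ are the points where $\varphi\in\pi\Z$. Hence
$\pi\nu=\sqrt E-\bar q/(2\sqrt E)+O(E^{-1})$, and squaring gives the second
inequality. It follows that a gap longer than $\sigma$ has label
$\nu\le C/\sigma$, and the first inequality then locates this gap.
\end{proof}

\begin{lemma}\label{lem:freq}
Let $|r-r'|\le1$ and $E\in\Sigma(r,\theta)$. There is $y\in\X$ such that
\[
\dist\bigl(E,\ \Sigma(r',\theta+y(r-r'))\bigr)
\le C(1+|E|)^{1/4}|r-r'|^{1/2}.
\]
\end{lemma}

\begin{proof}
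Assume $r\ne r'$. Put $H=H(v,r,\theta)$, $A=(1+|E|)^{1/2}$ and
$\ell=(A/|r-r'|)^{1/2}\ge1$. Take a unit vector $u$ in the domain of $H$ with
$\|(H-E)u\|\le1/\ell$. On $\R$, integration by parts gives $\|u'\|\le CA$.

Choose a real unit vector $\chi\in L^2(\X)$ supported in $[-\ell,\ell]$. On $\R$
we take it smooth with $\|\chi'\|+\|\chi''\|\le C/\ell$. On $\Z$ we take it with
$\|\chi(\cdot+1)-\chi\|\le C/\ell$. Let $\chi_y=\chi(\cdot-y)$. We have
$(H-E)\chi_yu=\chi_y(H-E)u+[H_0,\chi_y]u$, and the last term equals
\[
-2\chi_y'u'-\chi_y''u\qquad\text{or}\qquad
\sum_\pm\bigl(\chi_y(x\pm1)-\chi_y(x)\bigr)u(x\pm1).
\]
Integrating over $y\in\X$, with the counting measure on $\Z$, we obtain
\[
\int\|(H-E)\chi_yu\|^2\,dy\le(CA/\ell)^2,\qquad \int\|\chi_yu\|^2\,dy=1 .
\]
So for some $y$ we have $\chi_yu\ne0$ and
$\|(H-E)\chi_yu\|\le(CA/\ell)\|\chi_yu\|$. For $|x-y|\le\ell$, the potentials
$v(\theta+xr)$ and $v(\theta+y(r-r')+xr')$ differ by at most $C\ell|r-r'|$. The
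lemma follows, because $A/\ell=\ell|r-r'|=(A|r-r'|)^{1/2}$.
\end{proof}

\subsection{Counting the wide gaps}

Let $W_n$ be the supremum over $\theta\in\T^d$ of the number of gaps of
$\Sigma(r_n,\theta)$ that are longer than $\sigma_n$. It is finite, because the
spectrum is bounded on $\Z$, and by Lemma \ref{lem:high} on $\R$. The next lemma
is the main step. Its point is that the threshold drops from $\sigma_n$ to
$\sigma_{n+1}$ at almost no cost.

\begin{lemma}\label{lem:step}
If $n$ is large and $v$ is $(n,p)$-staggered, then
$(m_n-p)\,W_{n+1}\le m_nW_n$.
\end{lemma}

\begin{proof}
Fix $\theta\in\T^d$ and write $\sigma=\sigma_{n+1}$. Let $T$ be the connected
set $\theta+U_{n+1}\subset\T^d$, and put
\[
S=\Sigma(r_{n+1},\theta),\qquad S'=\bigcup_{\theta'\in T}\Sigma(r_n,\theta').
\]
Let $E_1<\dots<E_W$ be the midpoints of the gaps of $S$ longer than $\sigma$. We
must show that $(m_n-p)W\le m_nW_n$.

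\emph{Step 1. The sets $S$ and $S'$ are close.}
The $1$-neighborhoods of these gaps lie in an interval $I$, where
$I=[-C,C]$ if $\X=\Z$ and $I=[-C\sigma^{-2},C\sigma^{-2}]$ if $\X=\R$. By
Lemma \ref{lem:res}(c), $|r_n-r_{n+1}|=o(\sigma^\kappa)$. So in both cases the
error in Lemma \ref{lem:freq}, for the pair $r_n,r_{n+1}$ and for $E\in I$, is
$o(\sigma)$. By Lemma \ref{lem:res}(b), the change of phase in that lemma
preserves $T$. Moreover, for every $\theta'\in T$ the set
$\Sigma(r_{n+1},\theta')$ is at Hausdorff distance $o(\sigma)$ from $S$, by
Lemma \ref{lem:res}(d), (N2) and (N3). Therefore, for $n$ large independently of
$\theta$,
\begin{equation}\label{eq:close}
\begin{gathered}
\text{each point of $S\cap I$ is at distance less than $\sigma/4$ from $S'$,}\\
\text{each point of $S'\cap I$ is at distance less than $\sigma/4$ from $S$.}
\end{gathered}
\end{equation}

\emph{Step 2. Each $E_i$ determines its own label at the frequency $r_n$.}
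Since $\dist(E_i,S)>\sigma/2$, \eqref{eq:close} shows that $S'$ misses
$[E_i-\sigma/4,E_i+\sigma/4]$. Thus $N(\cdot\,;r_n,\theta')$ is constant on this
interval for every $\theta'\in T$. By (N3), the function
$\theta'\mapsto N(E_i;r_n,\theta')$ is then locally constant on $T$, so it is
equal to a constant $\nu_i$.

Apply \eqref{eq:close} to the endpoints of the gaps. We see that $S'$ has a
point below $E_1$, a point above $E_W$, and a point in each interval
$(E_i,E_{i+1})$. Each of them is a point of increase of
$N(\cdot\,;r_n,\theta')$ for some $\theta'\in T$. Hence the $\nu_i$ are labels,
and $\nu_1<\dots<\nu_W$.

\emph{Step 3. Double counting.}
By Lemma \ref{lem:res}(b), there is $\theta_0\in T$ with
$k_n\cdot\theta_0=0\bmod1$, and the points
$\theta_j=\theta_0+(j/m_n)u_n$, $0\le j<m_n$, also lie in $T$. By Step 2, the
interval $G_{i,j}=G(\nu_i;r_n,\theta_j)$ contains $E_i$ for all $i$ and $j$.

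Count the pairs $(i,j)$ for which $G_{i,j}$ is longer than $\sigma_n$. If
$G_{i,j}$ has length at most $\sigma_n$, its left endpoint lies in
$[E_i-\sigma_n,E_i]$. Since $v$ is staggered, for each $i$ this happens for at
most $p$ indices $j$. So there are at least $(m_n-p)W$ pairs. For fixed $j$, on
the other hand, these pairs give distinct gaps of $\Sigma(r_n,\theta_j)$ longer
than $\sigma_n$. So there are at most $m_nW_n$ pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Since $\sum1/m_n<\infty$, Lemma \ref{lem:step} shows that $W_n$ is bounded by
some integer $W_*$. Suppose that $\Sigma(v,\omega)$ has at least $W_*+1$ gaps,
and choose $W_*+1$ of them.

By Lemma \ref{lem:freq} with $r=r_n$ and $r'=\omega$, the middle thirds of these
gaps are disjoint from $\Sigma(r_n,0)$ for large $n$. Each of their endpoints
has compactly supported approximate eigenfunctions for $H(v,\omega,0)$, and
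$v(xr_n)\to v(x\omega)$ locally uniformly. So the distance from each endpoint to
$\Sigma(r_n,0)$ tends to zero. Hence for large $n$ the middle thirds lie in
distinct gaps of $\Sigma(r_n,0)$. These gaps are longer than $\sigma_n$, since
$\sigma_n\to0$. This contradicts $W_n\le W_*$.
\end{proof}

\subsection{Random translations of the narrow gaps}

\begin{proof}[Proof of Proposition \ref{prop:prob}]
For fixed $\lambda$, $\nu$ and phase, $g$ depends continuously on $V$. So
$\mathcal E_{n,R}$ is a union of open sets.

Write $\sigma=\sigma_n$ and $V_t=V_0+P_t$. The norms $\|V_t\|_{\rm Lip}$ are
bounded uniformly in $t$. The set of pairs $(\lambda,\theta)$ with
$1/R\le|\lambda|\le R$ and $k_n\cdot\theta=0\bmod 1$ contains a $\sigma$-dense
subset $\mathcal N$ with at most $C\sigma^{-d-1}$ elements. Suppose that
$V_t\in\mathcal E_{n,R}$. By (N3), there are $(\lambda,\theta)\in\mathcal N$,
distinct indices $j_0,\dots,j_p$ and a label $\nu$ such that
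\begin{equation}\label{eq:bad}
|g_i(\nu)-g_0(\nu)|\le C\sigma\qquad(1\le i\le p).
\end{equation}
Here $g_i(\nu)=g(\nu;r_n,\theta+(j_i/m_n)u_n)$ is computed for the potential
$\lambda V_t$. There are at most $Cm_n^{p+1}\sigma^{-d-1}$ choices of
$(\lambda,\theta,j_0,\dots,j_p)$. We fix one of them, and we condition on all
the variables $t_{n',j}$ with $n'\ne n$.

By Lemma \ref{lem:res}(a) and (b), the angle $k_n\cdot\theta'$ equals $j_i/m_n$
at every point $\theta'$ of the $r_n$-orbit of $\theta+(j_i/m_n)u_n$. So the
$n$-th term of \eqref{eq:probe} is constant along this orbit, and
\[
g_i(\nu)=\gamma_i(\nu)+\lambda\sigma^\beta t_{n,j_i},
\]
where $\gamma_i$ is the function $g_i$ computed with all $t_{n,j}$ set to zero.

We claim that the set
\[
\Gamma=\bigl\{(\gamma_i(\nu)-\gamma_0(\nu))_{1\le i\le p}:
\ \nu\text{ is a label}\bigr\}\subset\R^p
\]
is covered by $C\sigma^{-3}$ cubes of side $C\sigma$. Consider first the labels
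$\nu\le1/\sigma$; on $\Z$ there are no others. For them
$|\gamma_i(\nu)|\le C\sigma^{-2}$, by Lemma \ref{lem:high} on $\R$ and trivially
on $\Z$. Each $\gamma_i$ is nondecreasing, so the integer vector
$(\lfloor\gamma_i(\nu)/\sigma\rfloor)_{0\le i\le p}$ takes at most
$C\sigma^{-3}$ values. Each value accounts for one cube. For $\X=\R$ and
$\nu>1/\sigma$, Lemma \ref{lem:high} gives
\[
\gamma_i(\nu)-\gamma_0(\nu)=\bar q_i-\bar q_0+O(\sigma),
\]
where the mean values $\bar q_i$ do not depend on $\nu$. All these labels
together need only one more cube, and the claim is proved.

If \eqref{eq:bad} holds for some $\nu$, then the vector
$\bigl(\lambda\sigma^\beta(t_{n,j_0}-t_{n,j_i})\bigr)_{1\le i\le p}$ lies within
$C\sigma$ of one of these cubes. Given $t_{n,j_0}$, its coordinates are
independent and have densities at most $R\sigma^{-\beta}$. So the probability
of this event is at most $C\sigma^{-3}\sigma^{(1-\beta)p}$. Summing over all
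choices gives $Cm_n^{p+1}\sigma^{(1-\beta)p-d-4}\le Cm_n^{p+1}\sigma$.
\end{proof}

\section{Construction of the chains}\label{sec:chains}

In cases (a) and (b) we take $M=1$, and we choose primitive vectors $\hk_n$ in
$\Z^3=\Z^3\times\{0\}\subset\Z^D$. Then only the first three coordinates $w'$ of
$w$ matter. Let $z_n\in\Z^3$ be a primitive vector orthogonal to $\hk_n$ and
$\hk_{n+1}$. We have
\begin{equation}\label{eq:three}
\covol L_n=|z_n|\le|\hk_n|\,|\hk_{n+1}|,\qquad
Q_n=\frac{|z_n|}{|\hk_n|},\qquad e_n=\dist(w',\R z_n).
\end{equation}

\subsection{Very singular frequencies}

\begin{proof}[Proof of Proposition \ref{prop:chains}(a)]
Let $\psi(K)=\min\{|k\cdot w'|:k\in\Z^3,\ 0<|k|\le K\}$. Let $Y_1<Y_2<\cdots$ be
the points where this step function jumps. Let $y_j$ be a vector realizing
$\psi(Y_j)$. The $y_j$ are primitive and $|y_j|=Y_j$, so no two of them are
parallel. Letting $K$ increase to $Y_{j+1}$ in the hypothesis, we get for large
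$j$
\[
|y_{j+1}\cdot w'|<|y_j\cdot w'|\le Y_{j+1}^{-Y_{j+1}} .
\]
Let $\Pi_j$ be the plane spanned by $y_j$ and $y_{j+1}$. As in \eqref{eq:en},
the projection of $w'$ to $\Pi_j$ has length at most $2Y_{j+1}^{1-Y_{j+1}}$.
This length is positive and tends to zero, so $\Pi_{j-1}\ne\Pi_j$ for infinitely
many $j$. List these indices as $j_1<j_2<\cdots$, and put $\hk_n=y_{j_n}$ and
$K_n=Y_{j_n}$.

The planes $\Pi_{j_n},\dots,\Pi_{j_{n+1}-1}$ coincide, and this common plane
contains $\hk_n$ and $\hk_{n+1}$. Therefore
\[
e_n\le2K_{n+1}^{1-K_{n+1}}.
\]
The integer vectors $z_{n-1}$ and $z_n$ are not parallel, and the sine of the
angle between them is at most $(e_{n-1}+e_n)/|w'|$. Since $|z_{n-1}|\le K_n^2$,
we obtain
\[
1\le|z_{n-1}\times z_n|\le C|z_n|\,K_n^{3-K_n}.
\]
By \eqref{eq:three}, $K_{n+1}\ge Q_n\ge cK_n^{K_n-4}$. In particular
$K_{n+1}\ge K_n^2$ for large $n$, so $n^{-2}\log K_n\to\infty$. With
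$\sigma_n=K_n^{-K_n/4}$ we have $\sigma_{n+1}\le\sigma_n/2$,
$Q_n^{-1}=o(\sigma_n)$ and $e_n=o(\sigma_{n+1}^3)$.
\end{proof}

\subsection{Almost every pair of frequencies}

\begin{proof}[Proof of Proposition \ref{prop:chains}(b)]
Here $w'=(1,\alpha)$ with $\alpha=(\omega_1,\omega_2)$. Write $K=K_n$ and
$K'=K_{n+1}=K^{1.2}$. We first exclude two small sets of $\alpha\in\T^2$.

Let $\Omega_n$ be the set where $\dist(k\cdot\alpha,\Z)\le K'^{-2}$ for some
$k\in\Z^2$ with $0<|k|_\infty\le K$. Its measure is at most $CK^{-0.4}$.

Next, let $k,k'\in\Z^2$ be independent, with $|k|_\infty\le K$ and
$|k'|_\infty\le K'$. Consider the finite group
$\Xi=\{\xi\in\T^2:k\cdot\xi=k'\cdot\xi=0\bmod1\}$. Let $\Omega_n'$ be the union
of the parallelograms
\[
\xi+\{u\in\R^2:\ |k\cdot u|\le K^{-2},\ |k'\cdot u|\le K'^{-2}\}
\]
over all such pairs $k,k'$ and all $\xi\in\Xi$ of order at most $K^{2.15}$.

To bound its measure, let $\Delta=|\det(k,k')|\le2KK'$, and let $a$ be the
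greatest common divisor of the four coordinates of $k$ and $k'$. Each
parallelogram has area $4(KK')^{-2}/\Delta$. The group $\Xi$ is the product of
two cyclic groups, of orders $a$ and $\Delta/a$. A cyclic group has at most $q$
elements of order $q$, and $\Delta$ has at most $CK^{0.01}$ divisors. So $\Xi$
has at most $CaK^{2.16}$ elements of order at most $K^{2.15}$, and
\[
\operatorname{Leb}\Omega_n'\le CK^{2.16}(KK')^{-2}\sum_{k,k'}\frac a\Delta .
\]
Write $k$ as a positive multiple of a primitive vector $k^\circ$. Then
$a/\Delta\le1/|\det(k^\circ,k')|$. Given $k^\circ$, there are at most
$CK/|k^\circ|$ choices of $k$. For each value of $\det(k^\circ,k')$ there are at
most $CK'/|k^\circ|$ choices of $k'$. Hence
\[
\sum_{k,k'}\frac a\Delta\le CKK'\log K\sum_{0<|k^\circ|_\infty\le K}
|k^\circ|^{-2}\le CKK'\log^2K ,
\]
and $\operatorname{Leb}\Omega_n'\le CK^{-0.04}\log^2K$. By the Borel--Cantelli
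lemma, almost every $\omega$ is minimal and satisfies
$\alpha\notin\Omega_n\cup\Omega_n'$ for all large $n$. Fix such an $\omega$.

By Dirichlet's theorem there is a primitive $\hk_n\in\Z^3$ with
$|\hk_n\cdot w'|\le K_n^{-2}$ whose last two coordinates are at most $K_n$ in
modulus and not both zero. Then $|\hk_n|\le CK_n$. Since $\alpha\notin\Omega_n$,
we have $\hk_n\ne\pm\hk_{n+1}$, so these vectors are independent. By
\eqref{eq:en},
\[
e_n\le CK^{-2}K'/|z_n|\le CK^{-0.8}.
\]
In particular the first coordinate of $z_n$ is nonzero for large $n$, since
otherwise $e_n\ge1$. So $z_n=\pm q\,(1,\xi)$, where $\xi$ is a rational point
and $q$ is its order in $\T^2$. The last two coordinates of $\hk_n$ and
$\hk_{n+1}$ form independent vectors $k,k'$, and $\alpha$ lies in the
corresponding parallelogram around $\xi$. Since $\alpha\notin\Omega_n'$, we get
$|z_n|\ge q>K^{2.15}$. Consequently
\[
Q_n^{-1}\le CK^{-1.15},\qquad e_n\le CK^{-2.95}.
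\]
As $\sigma_n=K^{-1.1}$ and $\sigma_{n+1}^2=K^{-2.64}$, we have a chain.
\end{proof}

\subsection{Arbitrary frequencies}

\begin{proof}[Proof of Proposition \ref{prop:chains}(c)]
Let $M$ be the least integer with $2^{M-1}\ge s+2$. Then $M\le s+2$ and
$2^{M+1}\le8s+8$. Put $B=14s+13$, so that $D\ge30s+35>2B+2M+4$. Let
\[
\mathcal K(K)=\{k\in\Z^D:\ |k|\le K,\ |k\cdot w|\le K^{-B}\}.
\]
There are at least $cK^D$ integer vectors with $|k|\le K/2$, and the
corresponding values $k\cdot w$ are covered by $CK^{B+1}$ intervals of length
$K^{-B}$. Taking differences within the most populated interval, we get
\begin{equation}\label{eq:pigeon}
\#\mathcal K(K)\ge cK^{D-B-1},\qquad\text{where }\ D-B-1>D/2+M+1 .
\end{equation}
On the other hand, a subspace of dimension at most $M+1$ contains at most
$CK^{M+1}$ integer vectors with $|k|\le K$.

We choose $\hk_n\in\mathcal K(K_n)$ inductively, starting from a large $n_0$. By
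\eqref{eq:pigeon}, the first $M$ vectors can be taken independent. Suppose that
$\hk_n,\dots,\hk_{n+M-1}$ have been chosen and are independent. Put $K=K_{n+M}$,
so that their norms are at most $K_{n+M-1}=\sqrt K$. Consider the subspaces
spanned by $\Lambda_n$ and one vector $l\in\Z^D$ with $|l|\le(M+1)\sqrt K$.
There are at most $CK^{D/2}$ of them. By \eqref{eq:pigeon}, we can choose
$\hk_{n+M}\in\mathcal K(K)$ outside all of them. It is then independent of the
previous $M$ vectors.

Subtracting from $l_n$ an integer combination of $\hk_n,\dots,\hk_{n+M-1}$, we
may assume that $|l_n|\le Q_n+M\sqrt K$. The vector $\hk_{n+M}$ lies in the span
of $\Lambda_n$ and $l_n$, so $|l_n|>(M+1)\sqrt K$. Hence
\[
Q_n>\sqrt K=K_n^{2^{M-1}}\ge K_n^{s+2}.
\]
Finally, \eqref{eq:en} gives
\[
e_n\le(M+1)K_n^{-B}K_{n+1}\cdots K_{n+M}
=(M+1)K_n^{2^{M+1}-2-B}\le(M+1)K_n^{-6s-7}.
\]
As $\sigma_n=K_n^{-s-1}$ and $\sigma_{n+1}^3=K_n^{-6s-6}$, we have a chain.
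\end{proof}

\end{document}
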